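\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Integral points in the complement of two quadric surfaces}
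\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q_1,Q_2\subset\pp^3$ be smooth quadrics over a number field that meet transversally.
The complement of $Q_1\cup Q_2$ is a log Calabi--Yau threefold with no open algebraic torus.
In this article, we prove that its integral points are potentially dense, using the recently obtained zero-free half-plane for Hecke $L$-functions.
As a tool, we show that a rational function on an elliptic curve of large rank has values that are non-Wieferich at almost all primes of a given size.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The integral points of a variety are expected to be governed by its log canonical class.
Complements of hypersurfaces are the first test of this principle.
Let $B\subset\pp^n$ be a simple normal crossing divisor over a number field.
If $\deg B\geq n+2$, then Vojta's conjecture predicts that the integral points of $\pp^n\setminus B$ are never Zariski dense~\cite{Voj87}.
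If $\deg B\leq n+1$, then they should be \emph{potentially dense}, i.e., dense over the ring of $S$-integers of some finite extension.
This is a case of a problem of Hassett and Tschinkel~\cite{HT01} and of a conjecture of Campana~\cite{Cam11}.
The borderline is the log Calabi--Yau case $\deg B=n+1$.
For plane cubics, potential density is due to Silverman~\cite{Sil89} and Beukers~\cite{Beu95}.
Complements of more singular plane curves were studied by Levin and Yasufuku~\cite{LY19}.

For quartic surfaces there are five cases, according to the degrees of the components of $B$.
The complement of four planes is a torus.
In~\cite{CZ22}, Corvaja and Zucconi settled the case of a quadric and two planes, and Teranishi extended this to all dimensions~\cite{Ter24}.
To our knowledge, the other three cases have remained open: two quadrics, a plane and a cubic, and a smooth quartic.
Some of their degenerations are understood.
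Corvaja and Zucconi treated two quadrics with a common smooth conic, and a plane and a cubic with a common line.
Alves da Silva, Figueroa, and Moraga showed that the complement of two quadrics contains an open torus when the pair is log canonical of coregularity zero~\cite[Theorem 1.2]{AdSFM24}, which gives potential density at once.
In all these results, the curves along which the components meet are rational.
Two transversal quadrics meet along a curve of genus one, so the pair has coregularity one and there is no open torus.
In this article, we settle this case.

\begin{theorem}\label{thm:main}
Let $Q_1,Q_2\subset\pp^3$ be smooth quadric surfaces over a number field.
Assume that they meet transversally.
Then, the integral points of $\pp^3\setminus(Q_1\cup Q_2)$ are potentially dense.
\end{theorem}

In concrete terms, if $q_1$ and $q_2$ are the two quadratic forms, then over a suitable ring of $S$-integers the vectors at which both forms take unit values give a dense subset of $\pp^3$.
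Together with the nodal case, this covers every log canonical pair formed by two smooth quadrics.

\begin{corollary}\label{cor:nodal}
Let $Q_1,Q_2\subset\pp^3$ be smooth quadric surfaces over a number field.
Assume that $Q_1\cap Q_2$ is a reduced curve with at worst nodes.
Then, the integral points of $\pp^3\setminus(Q_1\cup Q_2)$ are potentially dense.
\end{corollary}

Example~\ref{ex:tangent} shows that some assumption on the intersection is needed.
The cases of a plane and a cubic and of a smooth quartic remain open.

The proof of Theorem~\ref{thm:main} has one input that is not classical.
This is the zero-free half-plane for Hecke $L$-functions of arbitrary number fields, stated as Theorem~\ref{thm:qrh} below.
It is taken from the recent preprint of Liu~\cite{Liu26}, which extends~\cite{Ope26}, and it is a weak form of the generalized Riemann hypothesis.
We use it only to prove Proposition~\ref{prop:sieve}.

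Although there is no open torus, the pencil spanned by the two boundary components yields a family of two-dimensional tori.
For a point $P$ of the base curve $E=Q_1\cap Q_2$, a unique member $q_2-\lambda(P)q_1$ of the pencil contains the tangent line at $P$.
This member splits on the osculating plane $\Pi_P$, and for general $P$ the splitting gives an open torus in $\Pi_P\setminus(Q_1\cup Q_2)$.
The torus has bad reduction along an ideal $(\delta)$ that grows with $P$, so it does not give integral points over a fixed ring.
We correct this by letting the point meet the tangent line modulo auxiliary primes.
At these primes we need units that are nearly primitive roots, in the spirit of~\cite{CW75,GM84}.
We also need a non-vanishing Fermat quotient (see Example~\ref{ex:wieferich}).

We get the latter by moving $P$ rather than the prime.
Let $\fp$ be a prime of degree one and norm $p$ in a number field $K$.
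We say that $\alpha\in K$ is \emph{non-Wieferich at $\fp$} if $\ord_\fp(\alpha^{p-1}-1)=1$.
The next two theorems do not depend on Theorem~\ref{thm:qrh}.

\begin{theorem}\label{thm:stepanov}
Let $E$ be an elliptic curve over a number field $K$ and let $\lambda\in K(E)$ be non-constant.
Let $\fp$ be a prime of degree one whose norm $p$ is large enough.
Assume that $n=\#E(\ff_p)$ is prime to $p$.
Then, we have
\[
\#\{P\in E(\oo_K/\fp^2)\mid nP=0,\ \lambda(P)^{p-1}=1\}\ll_{E,\lambda} p^{6/7}.
\]
\end{theorem}

This is an elliptic analogue of the bounds of Mit'kin~\cite{Mit92} and Heath-Brown~\cite{HB96} for the truncated logarithm.
It has the following global consequence, where $\hat h$ is the canonical height.

\begin{theorem}\label{thm:average}
Let $E$ and $\lambda$ be as above, and assume that $E(K)$ has a point of order two.
Let $G\subset E(K)$ be a free subgroup of rank $r\geq25$.
Let $y$ be large and set $L=y^{1/(r+3)}$.
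Then, there are at least $L$ points $P\in G$ with $\hat h(P)\ll L^{10}$ for which $\lambda(P)$ is non-Wieferich at all but $O(y/L)$ of the primes of degree one with norm in $(y,2y]$.
The implied constants only depend on $K$, $E$, $\lambda$, and $G$.
\end{theorem}

The primes in Theorem~\ref{thm:average} are only as large as a power of $\hat h(P)$.
Thus, we must multiply many of them to reach a given class modulo $\delta$, and this is where the zero-free half-plane is needed.

The sections are arranged in the following way.
Section~\ref{sec:prelim} collects preliminaries.
In Section~\ref{sec:planes}, we reduce density in an osculating plane to a system of congruences.
In Section~\ref{sec:wieferich}, we prove Theorem~\ref{thm:stepanov} and Theorem~\ref{thm:average}.
In Section~\ref{sec:primes}, we develop the tools to select the auxiliary primes.
In Section~\ref{sec:proof}, we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:nodal}.
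We close with examples and questions in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $K$ is a number field and $S$ is a finite set of places containing the infinite ones.
We write $\mathcal{A}(y)$ for the set of primes $\fp$ of $K$ of degree one with norm in $(y,2y]$, and $p$ for the norm of such a prime.
The symbol $\EE$ denotes an average over a finite set.
In this section, we fix the terminology and recall the facts about characters and elliptic curves that we use.

\subsection{Integral points}
In this subsection, we define potential density for the varieties of this article.

\begin{definition}
Let $q_1,q_2$ be quadratic forms in four variables over $R=\oo_{K,S}$, defining quadrics $Q_1,Q_2$.
A point of $\pp^3\setminus(Q_1\cup Q_2)$ is \emph{$R$-integral} if it is represented by a vector $X\in R^4$ with $q_1(X),q_2(X)\in R^*$.
The integral points are \emph{potentially dense} if, after enlarging $K$ and $S$, the $R$-integral points are Zariski dense.
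\end{definition}

Potential density is unaffected by linear changes of coordinates and by rescaling the forms over $\overline{\qq}$.

\subsection{Hecke characters}
In this subsection, we state the analytic input and two consequences of reciprocity.
All Hecke characters are primitive and of finite order.

\begin{theorem}[\cite{Liu26}]\label{thm:qrh}
There is an absolute constant $\theta<1$ such that, for every number field $K$ and every Hecke character $\psi$ of $K$ of finite order, the function $L(s,\psi)$ has no zeros with $\operatorname{Re}s>\theta$.
\end{theorem}

We fix such a $\theta\geq 1/2$.
Let $\psi$ be non-trivial of conductor $\mathfrak f$.
By the functional equation, the non-trivial zeros of $L(s,\psi)$ lie in the strip $1-\theta\leq\operatorname{Re}s\leq\theta$.
There are $O_K(\log(N\mathfrak f\,(|T|+2)))$ of them with imaginary part in $[T,T+1]$.
The explicit formula, used as in the proof of~\cite[Theorem 5.15]{IK04}, and partial summation give
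\begin{equation}\label{eq:pnt}
\sum_{\fp\in\mathcal A(y)}\psi(\fp)\ll_K y^\theta\log^2(y\,N\mathfrak f).
\end{equation}

If $K$ contains the $m$-th roots of unity, then we write $\leg{\alpha}{\fp}_m$ for the $m$-th power residue symbol.
As a function of $\fp$, it is the Hecke character attached to $K(\alpha^{1/m})$.
It is ramified at a prime $\mathfrak l\nmid m$ if and only if $m\nmid\ord_{\mathfrak l}\alpha$.

\begin{lemma}\label{lem:recip}
Let $m\geq2$ and assume that $K$ contains the $2m$-th roots of unity.
Let $M$ be a multiple of $m$, and let $\pi,\pi'$ generate distinct primes $\fp,\fp'$ of $\oo_K[1/M]$.
\begin{enumerate}
\item If $\pi'/\pi\in K_v^{*m}$ for all $v\mid M$, then $\leg{\pi'}{\fp}_m=\leg{\pi}{\fp'}_m$.
\item If $\epsilon\in\oo_K^*$ lies in $K_v^{*m}$ for all $v\mid M$, then $\leg{\epsilon}{\fp}_m=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $K$ is totally imaginary and $-1\in K^{*m}$.
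For $v\mid M$, the Hilbert symbols satisfy $(\pi,\pi')_v=(\pi,\pi)_v=(\pi,-1)_v=1$ in the first case and $(\epsilon,\pi)_v=1$ in the second.
Both claims follow from the product formula~\cite[Chapter VI, \S 8]{Neu99}.
\end{proof}

\subsection{Elliptic curves of large rank}
In this subsection, we raise the rank of an elliptic curve without adding roots of unity.

\begin{lemma}\label{lem:rank}
Let $E$ be an elliptic curve over a number field $K_0$ with rational $2$-torsion.
There is a multiple $\mu$ of $4$ with the following property.
For every $r$, there is a finite extension $K/K_0$ with $K\cap\qq^{\rm ab}=\qq(\zeta_\mu)$ and $\operatorname{rank}E(K)\geq r$.
\end{lemma}

\begin{proof}
Choose a multiple $\mu$ of $4$ with $K_0\cap\qq^{\rm ab}\subset\qq(\zeta_\mu)$ and set $K_1=K_0(\zeta_\mu)$.
Then, we have $K_1\cap\qq^{\rm ab}=\qq(\zeta_\mu)$.
Write $E$ as $Y^2=f(X)$, where $f$ is a split cubic.
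We choose $x_1,\dots,x_r\in K_1$ in turn.
Take a rational prime $\ell_i$ that splits completely in $K_1$, so large that $f$ is separable modulo the primes above $\ell_i$ and the $f(x_j)$ with $j<i$ are units there.
Let $\mathfrak l_i\neq\mathfrak l_i'$ lie above $\ell_i$.
Infinitely many $x_i$ satisfy $\ord_{\mathfrak l_i}f(x_i)=1$ and $\ord_{\mathfrak l_i'}f(x_i)=0$.
By Northcott's theorem, we can pick one for which $P_i=(x_i,\sqrt{f(x_i)})$ is not torsion.

Let $K=K_1(P_1,\dots,P_r)$.
The square root of a non-empty product of distinct $f(x_j)$, with largest index $i$, generates an extension that is ramified at $\mathfrak l_i$ and not at $\mathfrak l_i'$.
This extension is not contained in $K_1\qq^{\rm ab}$, where the two primes have the same inertia group.
Hence, we have $K\cap\qq^{\rm ab}=\qq(\zeta_\mu)$.
The points $P_i$ are independent because ${\rm Gal}(K/K_1)$ acts on them through distinct characters.
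\end{proof}

\section{Osculating planes}\label{sec:planes}

In this section, we restrict the pencil of quadrics to an osculating plane of its base curve.
The outcome is a criterion for the integral points to be dense in that plane.

\begin{notation}\label{not:quadrics}
Two smooth transversal quadrics can be diagonalized simultaneously over $\overline\qq$ (see~\cite[Proposition 2.1]{Rei72}).
After rescaling $q_2$, we may write
\[
q_1=\sum_{j=0}^3X_j^2,\qquad q_2=\sum_{j=0}^3\lambda_jX_j^2,
\]
where the $\lambda_j$ are distinct and different from $0$ and $1$.
We set $E=\{q_1=q_2=0\}$ and $\langle X,Y\rangle_i=q_i(X+Y)-q_i(X)-q_i(Y)$.
We say that $R=\oo_{K,S}$ is \emph{adapted} if it is a principal ideal domain in which $-1$, $2$, $\lambda_j$, $1-\lambda_j$, and $\lambda_i-\lambda_j$ for $i\neq j$ are squares of units.
In this case, the reduction of $E$ modulo any prime of $R$ is a smooth, geometrically irreducible curve of degree four.
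\end{notation}

For $P\in E$, let $e$ be a vector representing a point other than $P$ on the tangent line at $P$.
Since $E$ contains no line, the values $q_1(e)$ and $q_2(e)$ are not both zero.
Another choice of $e$ multiplies both by the same square.
Thus, we get a morphism
\[
\lambda\colon E\to\pp^1,\qquad\lambda(P)=q_2(e)/q_1(e).
\]
A ruling of $Q_i$ cuts a pencil of degree two on $E$, so some line of $Q_i$ is tangent to $E$.
Hence, $\lambda$ takes the values $0$ and $\infty$, and it is not constant.

\begin{lemma}\label{lem:plane}
Let $R$ be adapted and let $P\in E(K)$ satisfy $\lambda(P)\notin\{0,\infty,\lambda_0,\dots,\lambda_3\}$.
There are independent vectors $e_1,e_2,e_3\in R^4$ such that $e_1$ represents $P$, the vectors $e_1,e_2$ span the tangent line, and
\begin{equation}\label{eq:plane}
q_i(ze_1+xe_2+we_3)=a_i(zw-x^2)+b_ixw+c_iw^2
\end{equation}
for some $a_i,b_i,c_i\in R$.
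Set $\delta=a_1b_2-a_2b_1$ and $\gamma=a_1c_2-a_2c_1$.
Then, the following statements hold:
\begin{enumerate}
\item the elements $a_1,a_2,\delta$ are non-zero and pairwise coprime, and $\lambda(P)=a_2/a_1$;
\item we have $\log\#(R/a_1a_2\delta)\ll 1+{\rm ht}(\lambda(P))$, where ${\rm ht}$ is the logarithmic height; and
\item there is $w_0\in R$, coprime to $\delta$, with $\gamma w_0^2\equiv a_1-a_2\pmod\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_1$ be a primitive vector representing $P$.
As $E$ is smooth over $R$, the map $(\langle e_1,\cdot\rangle_1,\langle e_1,\cdot\rangle_2)\colon R^4\to R^2$ is onto.
Complete $e_1$ to a basis $e_1,e_2$ of its kernel and set $a_i=-q_i(e_2)$.
No reduction of $E$ contains a line, so $a_1$ and $a_2$ are coprime.
Choose $e_3$ mapping to $(a_1,a_2)$.
Then, equation~\eqref{eq:plane} holds and $e_1,e_2,e_3$ extend to a basis $e_1,\dots,e_4$ of $R^4$.

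The form $q=a_1q_2-a_2q_1$ restricts to $w(\delta x+\gamma w)$ on the span of $e_1,e_2,e_3$.
Its Gram matrix in the basis $e_1,\dots,e_4$ vanishes above the antidiagonal.
The antidiagonal entries are $u,\delta,\delta,u$, where $u=a_1\langle e_1,e_4\rangle_2-a_2\langle e_1,e_4\rangle_1$.
This is a unit, as the images of $e_3$ and $e_4$ form a basis of $R^2$.
Taking determinants, we get
\begin{equation}\label{eq:delta}
\delta^2R=\prod_{j=0}^3(a_2-\lambda_ja_1)R.
\end{equation}
This proves (1).
It also proves (2), since $a_2-\lambda_ja_1$ is the numerator of $\lambda(P)-\lambda_j$.

To prove (3), we work modulo a prime dividing $\delta$.
By~\eqref{eq:delta}, we have $a_2=\lambda_ja_1$ for some $j$.
So $q=a_1\sum_{i\neq j}(\lambda_i-\lambda_j)X_i^2$ has rank three, and its non-degenerate part has discriminant $a_1$ modulo squares.
On the other hand, we can write $q=\gamma w^2+ll'$ for two linear forms $l$ and $l'$.
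It follows that $\gamma\neq0$ and that the discriminant is $-\gamma$ modulo squares.
Therefore, $(a_1-a_2)/\gamma=(1-\lambda_j)a_1/\gamma$ is a non-zero square.
We conclude by Hensel's lemma and the Chinese remainder theorem.
\end{proof}

We write $\Pi_P\subset\pp^3$ for the plane spanned by $e_1,e_2,e_3$.
It is the osculating plane of $E$ at $P$.

\begin{proposition}\label{prop:criterion}
In the setting of Lemma~\ref{lem:plane}, let $w\in R$ be non-zero and coprime to $a_1$.
Assume that there are $u_1,u_2\in R^*$ and $x\in R$ with
\begin{equation}\label{eq:system}
a_1u_2-a_2u_1=w(\delta x+\gamma w)
\quad\text{and}\quad
a_1x^2+u_1\equiv0\pmod w.
\end{equation}
Then, the $R$-integral points are Zariski dense in $\Pi_P$.
\end{proposition}

\begin{proof}
Set $v_i=u_i+a_ix^2-b_ixw-c_iw^2$.
The first condition says that $a_1v_2=a_2v_1$, so $(v_1,v_2)=t(a_1,a_2)$ for some $t\in R$.
The second condition says that $w$ divides $v_1$, so $t=zw$ for some $z\in R$.
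By~\eqref{eq:plane}, we have $q_i(ze_1+xe_2+we_3)=u_i$.

If we replace $u_1,u_2$ with units congruent to them modulo $\delta w^2$, then~\eqref{eq:system} still holds after changing $x$ by a multiple of $w$.
As $R^*$ is infinite, these pairs of units are dense in $\mathbb A^2$.
The corresponding vectors lie in the affine plane on which the third coordinate equals $w$, and their images under $(q_1,q_2)$ are dense.
Hence, they are dense in that affine plane.
\end{proof}

\section{Wieferich points on elliptic curves}\label{sec:wieferich}

In this section, we prove Theorem~\ref{thm:stepanov} and Theorem~\ref{thm:average}.
First, we show that the points counted in Theorem~\ref{thm:stepanov} reduce to zeros of a function with a simple derivative.
Then, we apply Stepanov's method, as in~\cite{Mit92,HB96}.

\begin{notation}\label{not:stepanov}
Let $d=\deg\lambda$.
For $p$ large, we have $p>d$, the ring $\oo_K/\fp^2$ is $W=\zz/p^2$, the curve $E$ reduces to an elliptic curve $\mathcal E$ over $W$, and $\lambda$ reduces to a finite morphism $\mathcal E\to\pp^1_W$ of degree $d$.
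A bar denotes reduction modulo $p$.
Let $O$ be the origin, let $\omega$ be a generator of the invariant differentials, and let $D$ be the dual derivation.
Let $V\subset\mathcal E\setminus O$ be the open set on which $\lambda$ is invertible and \'etale.
The reduced divisor $\Sigma=\bar E\setminus\bar V$ has degree at most $4d+1$.
The function $g=\lambda/D\lambda$ on $\bar E$ is a unit on $\bar V$, and $1/g$ has at most $2d$ poles, all simple.
We write $\cL(\cdot)$ for Riemann--Roch spaces on $\bar E$.
\end{notation}

The operator $\phi^2-a\phi+p$ in the next proof comes from Buium's theory of differential characters~\cite{Bui95}.

\begin{lemma}\label{lem:Phi}
There is a function $\Phi\in\ff_p(\bar E)$, regular on $\bar V$, with the following properties:
\begin{enumerate}
\item if $P\in V(W)$ satisfies $nP=0$ and $\lambda(P)^{p-1}=1$, then $\Phi(\bar P)=0$;
\item the degree of $\Phi$ is at most $(2d+1)p$; and
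\item we have $D\Phi=ng^{p-1}+r_0$ for some $r_0\in\cL(2O)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau$ be a parameter at $O$ with $d\tau=\omega$ along $O$.
Let $U\subset\mathcal E$ be open and let $f\colon U\to\mathcal E$ be a morphism that reduces to the zero map.
Then, $f^*\tau=p\,[f]$ for a unique $[f]\in\oo(\bar U)$.
The bracket is additive in $f$, and $f^*\omega=p\,d[f]$.

Set $a=p+1-n$, so that ${\rm Fr}^2-a\,{\rm Fr}+p=0$ on $\bar E$.
For a lift $\psi\colon U\to U$ of Frobenius, we define $F_\psi,b_\psi\in\oo(\bar U)$ by
\[
F_\psi=[\psi\circ\psi-a\psi+p\cdot{\rm id}],\qquad\psi^*\omega=p\,b_\psi\,\omega.
\]
As $(\psi\circ\psi)^*\omega=0$, we have $DF_\psi=1-ab_\psi$.
Let $\psi'$ be another lift.
Its differential vanishes modulo $p$, so $\psi'\circ\psi=\psi'\circ\psi'$.
Hence, $\psi\circ\psi-\psi'\circ\psi'=(\psi-\psi')\circ\psi$, and we get
\begin{equation}\label{eq:lifts}
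F_\psi-F_{\psi'}=[\psi-\psi']^p-a[\psi-\psi'],\qquad D[\psi-\psi']=b_\psi-b_{\psi'}.
\end{equation}

Since $\lambda$ is \'etale on $V$, there is a unique lift $\phi\colon V\to V$ of Frobenius with $\phi^*\lambda=\lambda^p$.
From $\omega=g\,d\lambda/\lambda$, we get $b_\phi=g^{p-1}$.
Cover $\mathcal E$ by affine open sets $U_i$ with lifts $\psi_i$, and set $h_i=[\phi-\psi_i]\in\ff_p(\bar E)$.
The function $h_i-h_j$ is regular on $\bar U_i\cap\bar U_j$.
As $H^1(\bar E,\oo(O))=0$, there is $h\in\ff_p(\bar E)$ such that each $h-h_i$ is regular on $\bar U_i$, except for at most a simple pole at $O$.
In particular, $h$ is regular on $\bar V$.
We define
\[
\Phi=F_\phi-h^p+h.
\]

Let $P$ be as in (1).
The points $P$ and $\phi(P)$ have the same reduction and the same image under $\lambda$, so they are equal.
Therefore, $pF_\phi(\bar P)=\tau(nP)=0$.
As $h(\bar P)\in\ff_p$, we get $\Phi(\bar P)=0$.

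By~\eqref{eq:lifts}, we have
\[
\Phi=F_{\psi_i}+nh_i+(h-h_i)-(h-h_i)^p.
\]
So $\Phi-nh_i$ is regular on $\bar U_i$, except for a pole of order at most $p$ at $O$.
Taylor's formula gives $\lambda^p-\psi_i^*\lambda=p\,h_i\,(D\lambda)^p$.
Thus, $h_i(D\lambda)^p$ is regular at the points of $\bar U_i$ where $\lambda$ is regular.
The same holds with $1/\lambda$ in place of $\lambda$.
Hence, the poles of $h_i$ on $\bar U_i$ are bounded by $p$ times the ramification divisor of $\lambda$, which has degree $2d$.
This proves (2).

Finally, we have $D\Phi=1-ag^{p-1}+Dh$.
On $\bar U_i$, we can write $Dh-g^{p-1}=D(h-h_i)-b_{\psi_i}$, so $Dh-g^{p-1}\in\cL(2O)$.
As $1-a\equiv n\pmod p$, this proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stepanov}]
Reduction is injective on the $n$-torsion of $\mathcal E(W)$, and $\Sigma$ has bounded degree.
So it suffices to bound the set $\mathcal Z$ of zeros of $\Phi$ in $\bar V(\ff_p)$.
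We may assume that there is a point $Z\in\mathcal Z$.
Choose $t\in\cL(3O)$, defined over $\ff_p$, with a simple zero at $Z$.
From now on, we work over $k=\overline{\ff}_p$.
Set
\[
J=\lfloor p^{1/7}\rfloor,\qquad A=\lfloor cJ^2\rfloor,\qquad N=AJ,
\]
where $0<c<1$ will only depend on $d$.
Let $Y\neq O$ be a zero or a pole of $\lambda$, with local parameter $z$.
Choose a basis $r_1,\dots,r_A$ of $\cL(AO)$ such that $r_i$ has leading term $z^{n_i}$ at $Y$, for distinct integers $0\leq n_i\leq A$.

\medskip
\noindent\textit{Step 1:} No non-trivial linear combination of the functions $r_i\Phi^j$, with $0\leq j<J$, vanishes to order at least $p$ at $Z$.
\medskip

Extend $D$ to the polynomial ring $k(\bar E)[T]$ by $DT=ng(Z)/g+r_0$.
The ideal $t^p\oo_Z$ is stable under $D$, and $g^p\equiv g(Z)$ modulo this ideal.
By Lemma~\ref{lem:Phi}.(3), the substitution $T\mapsto\Phi$ gives a map $\oo_Z[T]\to\oo_Z/t^p$ that commutes with $D$.
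Consider the $N\times N$ Wronskian
\[
\Delta=\det\left(D^s(r_iT^j)\right),
\]
with rows indexed by $0\leq s<N$ and columns by the pairs $(i,j)$.
Translating $T$ by an element of $k$ commutes with $D$ and acts unipotently on the span of the $r_iT^j$.
Hence, $\Delta$ does not involve $T$.
The entries of row $s$ have coefficients in $\cL((A+2s)\Sigma)$, so $\Delta\in\cL(N(A+2N)\Sigma)$.

We argue that $\Delta\neq0$.
Replacing $D$ with its multiple $\vartheta=z\,d/dz$ multiplies $\Delta$ by a non-zero function.
We have $\vartheta T\equiv\rho\pmod z$, where $\rho=ng(Z)\ord_Y\lambda$ is non-zero in $k$.
Therefore, $z^{-n_i}\vartheta^s(r_iT^j)$ lies in $k[[z]][T]$, and its value at $z=T=0$ is
\[
(n_i+\rho\,\partial_T)^sT^j\big|_{T=0}=\rho^j\,j!\binom sj n_i^{s-j}.
\]
The $n_i$ are distinct modulo $p$ and $J<p$.
Up to non-zero column factors, these values form an invertible confluent Vandermonde matrix.
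Thus, $\Delta\neq0$.

If the claim of this step failed, then the columns would satisfy a non-trivial $k$-linear relation in $\oo_Z/t^p$.
Then, $\Delta$ would vanish to order at least $p$ at $Z$.
This is impossible for $p$ large, since $\deg\Delta\ll J^6\leq p^{6/7}$.

\medskip
\noindent\textit{Step 2:} We construct a function vanishing to order $A$ on $\mathcal Z$.
\medskip

Consider the functions
\[
\Psi=\sum_{l=0}^{J-1}\sum_{i=1}^A\sum_{j=0}^{J-1}c_{lij}\,t^{pl}r_i\Phi^j,\qquad c_{lij}\in k.
\]
By Step 1, applied to the least $l$ that occurs, we have $\Psi\neq0$ unless all the $AJ^2$ coefficients vanish.
The derivation $D$ kills $t^p$ and $g^p$, and $D\Phi=ng^p/g+r_0$.
By induction, $D^s(r_i\Phi^j)$ is a polynomial in $\Phi$ and $g^p$ of total degree at most $j$, with coefficients in $\cL((A+2s)\Sigma)$.
On $\mathcal Z$, we have $\Phi=0$, $t^p=t$, and $g^p=g$.
Making these substitutions, we find that $D^s\Psi$ agrees on $\mathcal Z$ with a function
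\[
\Psi_s\in\cL\big((A+2s+(2d+3)J)\Sigma\big)
\]
that depends linearly on the $c_{lij}$.
For $p$ large we have $J\leq A$, so the vanishing of $\Psi_0,\dots,\Psi_{A-1}$ imposes at most $CA^2$ linear conditions, where $C\geq1$ only depends on $d$.
Taking $c<1/C$, we get a solution $\Psi\neq0$.
As $A<p$, this function vanishes to order at least $A$ at each point of $\mathcal Z$.
By Lemma~\ref{lem:Phi}.(2), it has degree $O(pJ)$.
We conclude that $\#\mathcal Z\ll pJ/A\ll p^{6/7}$.
\end{proof}

Now, we average over the Mordell--Weil group.
The count of exceptional primes below is the one used by Gupta and Murty~\cite{GM86}.

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Fix an isomorphism $v\mapsto P_v$ from $\zz^r$ to $G$, and let $|v|$ be the maximum norm.
We have $\hat h(P_v)\ll|v|^2$.
Call $\fp\in\mathcal A(y)$ \emph{exceptional} if $P_v\equiv O\pmod\fp$ for some $v$ with $0<|v|\leq L$.
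Such a prime divides the denominator of the abscissa of $P_v$, so each $v$ accounts for $O(L^2)$ primes.
Thus, there are $O(L^{r+2})=O(y/L)$ exceptional primes.

Let $\mathcal B=\zz^r\cap[1,L^5]^r$ and let $\fp$ be non-exceptional.
We claim that $\lambda(P_v)$ is non-Wieferich at $\fp$ for all but $O(\#\mathcal B/L)$ vectors $v\in\mathcal B$.
Summing over $\fp$ then shows that at least half of the points $P_v$ with $v\in\mathcal B$ have the required property.

The number $n=\#E(\ff_p)$ is even and less than $2p$, so it is prime to $p$.
Let $\Lambda$ be the kernel of $\zz^r\to E(\ff_p)$.
Its index divides $n$, and its non-zero vectors have norm greater than $L$.
Hence, each coset of $\Lambda$ meets $\mathcal B$ in $O(\#\mathcal B/L^r)$ vectors.
In particular, we may discard the $v$ for which $P_v$ reduces into $\Sigma$.
Call a remaining $v$ \emph{bad} if $\lambda(P_v)^{p-1}\equiv1\pmod{\fp^2}$.
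By Minkowski's second theorem, $\Lambda$ contains independent vectors $v_1,\dots,v_r$ with $\prod|v_i|\leq[\zz^r:\Lambda]\leq4y$.
They satisfy $|v_i|\leq4y/L^{r-1}=4L^4$, and they span a sublattice of index at most $r!$ in $\Lambda$.

\medskip
\noindent\textit{Case 1:} All the $P_{v_i}$ vanish in $\mathcal E(W)$.
\medskip

Then, the image of $\zz^r$ in $\mathcal E(W)$ has order prime to $p$, so it is killed by $n$.
By Theorem~\ref{thm:stepanov}, the number of bad vectors is $O(y^{6/7}\#\mathcal B/L^r)$.
This is $O(\#\mathcal B/L)$ because $r\geq25$.

\medskip
\noindent\textit{Case 2:} Some $P_{v_i}$ has order $p$ in $\mathcal E(W)$.
\medskip

Assume that $v$ and $v+jv_i$ are both bad.
The two values of $\lambda$ are $(p-1)$-st roots of unity in $W$ with the same reduction, so they are equal.
As $\lambda$ is \'etale on $V$, the two points agree in $\mathcal E(W)$, and so $p\mid j$.
Since $|j|\leq L^5<p$, we get $j=0$.
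Thus, each coset of $\zz v_i$ contains at most one bad vector.
The number of cosets meeting $\mathcal B$ is $O(\#\mathcal B\,|v_i|/L^5)=O(\#\mathcal B/L)$.
\end{proof}

\section{Primes with prescribed residue symbols}\label{sec:primes}

In this section, we give two tools for choosing the auxiliary primes.
The first provides well-distributed primes for which $p-1$ has few small factors.
The second selects primes whose mutual residue symbols satisfy given equations.

\begin{notation}\label{not:ray}
Let $\mu$ be a multiple of $4$ and assume that $K\cap\qq^{\rm ab}=\qq(\zeta_\mu)$.
Let $M$ be a positive integer divisible by $\mu$ and by the discriminant of $K$.
Let $\fm=M^j\oo_K$, where $j\geq2$ is so large that, for all $v\mid M$, the elements of $K_v$ congruent to $1$ modulo $\fm$ are $\mu$-th powers.
For a prime $\fp\nmid M$ of degree one, we set
\[
t_\fp=(p-1)/\mu.
\]
We fix a ray class $\mathfrak c$ modulo $\fm$ on which $t_\fp$ is coprime to $M$.
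To see that it exists, choose an integer $t$ with $t\equiv1$ modulo the primes dividing $\mu$, and $1+\mu t\equiv-1$ modulo the other primes dividing $M$.
By the assumption on $K$ and Chebotarev's theorem, some $\fp$ has $p\equiv1+\mu t\pmod{\mu M}$.
This congruence only depends on the ray class of $\fp$.
\end{notation}

\begin{proposition}\label{prop:sieve}
For every $\varepsilon>0$, there are constants $0<\kappa<1$ and $C$, only depending on $\varepsilon$, with the following property.
In the setting of Notation~\ref{not:ray}, assume that $M$ is divisible by all primes up to $C$.
Let $\cP_0$ be the set of $\fp\in\mathcal A(y)\cap\mathfrak c$ for which $t_\fp$ has no prime factor below $y^\kappa$.
Then, for $y$ large, we have $\#\cP_0\gg y/\log^2y$ and
\[
\Big|\sum_{\fp\in\cP_0}\psi(\fp)\Big|\leq\varepsilon\,\#\cP_0
\]
for every Hecke character $\psi$ that is ramified at some prime not dividing $M$ and whose conductor satisfies $\log N\mathfrak f\leq y^\kappa$.
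\end{proposition}

\begin{proof}
We take $\kappa<(1-\theta)/4$ and set $\sigma=(1-\theta)/(2\kappa)$.
Let $d<y^{(1-\theta)/2}$ be squarefree and coprime to $M$.
Let $\mathcal A_d$ be the set of $\fp\in\mathcal A(y)\cap\mathfrak c$ with $p\equiv1\pmod d$.
We detect these conditions with the characters $\xi\cdot(\chi\circ N)$, where $\xi$ is a ray class character modulo $\fm$ and $\chi$ is a Dirichlet character modulo $d$.
If $\chi\neq1$, then this product is ramified above a prime factor of $d$, because $K/\qq$ is unramified there.
So~\eqref{eq:pnt} gives
\[
\#\mathcal A_d=X/\varphi(d)+O(y^{\theta+2\kappa}),\qquad X=\#\mathcal A(y)/\#{\rm Cl}_\fm\gg y/\log y.
\]
Let $\ell_0\nmid M$ be a rational prime above which $\psi$ is ramified.
If $\ell_0\nmid d$, then all the characters $\psi\,\xi\cdot(\chi\circ N)$ are non-trivial.
Hence, we have
\begin{equation}\label{eq:twisted}
\sum_{\fp\in\mathcal A_d}\psi(\fp)\ll y^{\theta+2\kappa}.
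\end{equation}
Summed over $d$, these error terms are $o(y/\log^2y)$.

We apply the fundamental lemma of sieve theory~\cite[Lemma 6.3]{IK04}, in dimension one and with level $y^{(1-\theta)/2}$.
It gives
\[
\#\cP_0=\big(1+O(e^{-\sigma})+o(1)\big)X\mathcal V,\qquad
\mathcal V=\prod_{\ell<y^\kappa,\ \ell\nmid M}\Big(1-\frac1{\ell-1}\Big)\gg\frac1{\log y},
\]
with an absolute constant in $O(e^{-\sigma})$.
Let $\nu(\fp)=\sum_{d\mid p-1}\rho_d$ be the upper bound weight of the same lemma for the sifting primes other than $\ell_0$.
Here, $|\rho_d|\leq1$, and $\nu$ majorizes the indicator function of $\cP_0$ on $\mathcal A_1$.
As $\ell_0>C$, we have
\[
\sum_{\fp\in\mathcal A_1}\nu(\fp)\leq\big(1+O(e^{-\sigma}+1/C)+o(1)\big)X\mathcal V,
\]
again with an absolute constant.
By~\eqref{eq:twisted}, the sum of $\nu\psi$ over $\mathcal A_1$ is $o(X\mathcal V)$.
Therefore,
\[
\Big|\sum_{\fp\in\cP_0}\psi(\fp)\Big|\leq\sum_{\fp\in\mathcal A_1}\nu(\fp)-\#\cP_0+o(X\mathcal V)\leq\big(O(e^{-\sigma}+1/C)+o(1)\big)X\mathcal V.
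\]
It suffices to take $\kappa$ small and $C$ large in terms of $\varepsilon$.
\end{proof}

The second tool is combinatorial.
It concerns the degrees modulo $m$ in a pseudorandom weighted graph (compare~\cite{FHK23} for random graphs).
We use a Fourier expansion of the kind found in~\cite{HB93}.

\begin{definition}\label{def:test}
Let $m\geq2$ be even and let $\boldsymbol\mu_m\subset\mathbb C^*$ be the group of $m$-th roots of unity.
Let $k$ be a positive integer, $\cP$ a finite set, and $H$ a finite abelian group.
Let $h\colon\cP\to H$ be a map and let $s\colon\cP\times\cP\to\boldsymbol\mu_m$ be a symmetric map.
A \emph{test function} is a function on $\cP$ of the form
\[
\psi(x)=\chi(h(x))\prod_{x'\in\cP}s(x,x')^{e(x')},
\]
where $\chi$ is a character of $H$ and $e\colon\cP\to\zz/m$ is non-zero at no more than $2k$ points.
We call it \emph{non-trivial} if $(\chi,e)\neq(1,0)$.
We set $\varepsilon_m=(2m)^{-6m}$.
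\end{definition}

\begin{proposition}\label{prop:graph}
In the setting of Definition~\ref{def:test}, assume that $k$ is large in terms of $m$ and that $\log\#H\leq k/1000$.
Let $\tau\colon\cP\to\boldsymbol\mu_m$ be a map.
Let $\cP_1,\dots,\cP_k\subset\cP$ be disjoint subsets with at least $k$ elements each.
Assume that the following conditions hold for every $i$:
\begin{enumerate}
\item $|\EE_{\cP_i}\psi|\leq\varepsilon_m$ for every non-trivial test function $\psi$; and
\item $|\EE_{\cP_i}\psi\tau^{m/2}|\leq0.95$ for every test function $\psi$.
\end{enumerate}
Then, for every $h_0\in H$, there are elements $x_i\in\cP_i$ with
\[
\prod_{i=1}^kh(x_i)=h_0\qquad\text{and}\qquad\prod_{j\neq i}s(x_i,x_j)=\tau(x_i)\ \text{ for all }i.
\]
\end{proposition}

\begin{proof}
Choose the $x_i\in\cP_i$ uniformly and independently.
By orthogonality, the probability of success is $(m^k\#H)^{-1}\sum_{\chi,\alpha}\bar\chi(h_0)T(\chi,\alpha)$, where $\alpha$ runs over $(\zz/m)^k$ and
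\[
T(\chi,\alpha)=\EE\ \prod_i\chi(h(x_i))\,\tau(x_i)^{-\alpha_i}\prod_{i<j}s(x_i,x_j)^{\alpha_i+\alpha_j}.
\]
We have $T(1,0)=1$.
We show that the sum of the other $|T(\chi,\alpha)|$ tends to zero with $k$.
Call $\alpha$ \emph{special} if there is $a\in\{0,m/2\}$ such that $\alpha_i=a$ for all but at most $\beta k$ indices.
We fix $0<\beta<1/(3m)$ so small that there are at most $1.02^k$ special vectors for $k$ large.

\medskip
\noindent\textit{Case 1:} The vector $\alpha$ is special and $(\chi,\alpha)\neq(1,0)$.
\medskip

Fix the $x_j$ with $\alpha_j\neq a$.
As $2a=0$, the average over the other variables is a product of at least $k/2$ averages in one variable.
Each has absolute value at most $0.95$, by (1) if $a=0$ and by (2) if $a=m/2$.
So these terms contribute at most $\#H\cdot1.02^k\cdot0.95^{k/2}\leq0.996^k$.

\medskip
\noindent\textit{Case 2:} The vector $\alpha$ is not special.
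\medskip

Some value $a$ is taken by at least $k/m$ entries.
If $2a=0$, then let $I$ be the set of indices with this value and let $J$ be its complement.
If $2a\neq0$, then split the set of indices with this value into two nearly equal parts $I$ and $J$.
In both cases, we have $\#I\geq k/(3m)$, $\#J\geq\beta k$, and $a+\alpha_j\neq0$ for $j\in J$.
Fix the variables outside $I\cup J$.
The remaining average has the form
\[
\EE\ f(x_I)\,f'(x_J)\prod_{i\in I,\,j\in J}s(x_i,x_j)^{a+\alpha_j},\qquad|f|=|f'|=1.
\]
By the Cauchy--Schwarz inequality, the square of its absolute value is at most
\[
\EE_{x_J,x_J'}\prod_{i\in I}\Big|\EE_{x\in\cP_i}\prod_{j\in J}\big(s(x,x_j)/s(x,x_j')\big)^{a+\alpha_j}\Big|.
\]
The inner product is a non-trivial test function unless $x_J=x_J'$.
By (1), the last expression is at most $k^{-\beta k}+\varepsilon_m^{k/(3m)}\leq2(2m)^{-2k}$.
So these terms contribute at most $2^{1-k}\#H$.
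\end{proof}

\section{Complements of two quadrics}\label{sec:proof}

In this section, we combine the previous three sections to prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use Notation~\ref{not:quadrics} and proceed in five steps.

\medskip
\noindent\textit{Step 1:} We choose the ring.
\medskip

Pick a point $O\in E$ with $\lambda(O)=1$ as the origin.
Let $K_0$ be a number field containing the square roots required in Notation~\ref{not:quadrics}, over which $O$ and the $2$-torsion are rational, and over which $q_1$ restricts to the square of a linear form on the tangent line at $O$.
Let $\mu$ be given by Lemma~\ref{lem:rank} and set $m=\mu/2$.
Let $\kappa$ and $C$ be given by Proposition~\ref{prop:sieve} for $\varepsilon=\varepsilon_m/(8\mu)$.
Set $r=\lceil100/\kappa\rceil$, and let $K$ be given by Lemma~\ref{lem:rank}.
This order of choices is possible because $\kappa$ does not depend on $K$.

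Choose $M$, $\fm$, and $\mathfrak c$ as in Notation~\ref{not:ray}, so that $M$ is divisible by all primes up to $C$ and $\oo_K[1/M]$ is adapted, with unit rank at least $1/\kappa$.
Let $\eta$ generate a prime $\mathfrak q$ of $\oo_K[1/M]$.
We set
\[
R=\oo_{K,S}=\oo_K[1/M][1/\eta].
\]
For $P\in E(K)$, we use the notation of Lemma~\ref{lem:plane}.
Let $v$ be a finite place.
If $P$ is $v$-adically close to $O$, then $\lambda(P)$ is a $\mu$-th power in $K_v$, and $-a_1=q_1(e_2)$ is a square in $K_v$.
The groups $E(K_v)$ are profinite.
Hence, there is a free subgroup $G\subset E(K)$ of rank $r$ on which both conditions hold for all $v\in S$.

Let $y$ be large, and set $L=y^{1/(r+3)}$ and $k=\lceil L^{11}\rceil$.
Note that $L\leq y^{\kappa/100}$.
Let $P\in G$ be any of the points of Theorem~\ref{thm:average}, other than the finitely many excluded in Lemma~\ref{lem:plane}.
We will show that the $R$-integral points are dense in $\Pi_P$.
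The number of such $P$ tends to infinity with $y$, and a plane contains at most four points of $E$.
So this proves the theorem.
From now on, the implied constants do not depend on $y$ or $P$, and we write $\lambda$ for $\lambda(P)$.
By Lemma~\ref{lem:plane}.(2), we have
\begin{equation}\label{eq:size}
\log\#(R/a_1a_2\delta)\ll L^{10}.
\end{equation}

\medskip
\noindent\textit{Step 2:} We define a set of admissible primes.
\medskip

Let $\cP_0$ be as in Proposition~\ref{prop:sieve}.
It is disjoint from $S$ for $y$ large.
Let $\cP$ be the set of $\fp\in\cP_0$ satisfying the following conditions:
\begin{enumerate}
\item[(i)] $\lambda$ is non-Wieferich at $\fp$, and $\fp\nmid a_1a_2\delta$;
\item[(ii)] $t_\fp$ is coprime to $\#(R/\delta)^*$;
\item[(iii)] the index of the image of $R^*$ in $\ff_p^*$ is coprime to $t_\fp$; and
\item[(iv)] $\lambda$ is a $\mu$-th power and $-a_1$ is a square modulo $\fp$.
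\end{enumerate}
Condition (i) fails for $O(y/L+L^{10})$ primes.
A prime number $\ell\geq y^\kappa$ divides $t_\fp$ for $O(y^{1-\kappa})$ primes $\fp$.
So, by~\eqref{eq:size}, condition (ii) fails for $O(L^{10}y^{1-\kappa})$ primes.
For (iii), we argue as in~\cite{GM84}.
Fix $\rho\geq1/\kappa$ independent units of $R$.
If (iii) fails, then the image of $R^*$ has at most $2y^{1-\kappa}$ elements.
Hence, $\fp$ divides $u-1$ for a non-trivial monomial $u$ in these units whose exponents are bounded by $T=(2y^{1-\kappa})^{1/\rho}$.
There are $O(T^{\rho+1})=O(y^{1-\kappa^2})$ such primes.
Altogether, (i)--(iii) exclude $o(\#\cP_0)$ primes.

Let $\mathcal K$ be the group of Hecke characters generated by $\leg{\lambda}{\cdot}_\mu$ and $\leg{-a_1}{\cdot}_2$.
It has order at most $2\mu$.
By the choice of $G$, its elements are trivial at the places of $S$, and they can only ramify at the primes of $R$ dividing $a_1a_2$.
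As $R$ is principal, a non-trivial element does ramify at such a prime.
Averaging over $\mathcal K$ detects condition (iv).
Thus, uniformly in the Hecke character $\psi$, we have
\[
\sum_{\fp\in\cP}\psi(\fp)=\frac1{\#\mathcal K}\sum_{\xi\in\mathcal K}\ \sum_{\fp\in\cP_0}(\psi\xi)(\fp)+o(\#\cP_0).
\]
For $\psi=1$, Proposition~\ref{prop:sieve} gives $\#\cP\geq\#\cP_0/(3\mu)$.
Now, let $\psi$ have conductor with $\log N\mathfrak f\ll k\log y$.
Assume that it is ramified at $\mathfrak q$, at a prime of $\cP$, or at a prime of $R$ dividing $\delta$.
Then, every $\psi\xi$ is ramified there too, and Proposition~\ref{prop:sieve} gives
\begin{equation}\label{eq:bias}
|\EE_\cP\,\psi|\leq3\mu\varepsilon+o(1)=\tfrac38\varepsilon_m+o(1).
\end{equation}

\medskip
\noindent\textit{Step 3:} We define the maps $h$, $s$, and $\tau$.
\medskip

The primes of $\cP$ lie in one ray class.
So we can choose a generator $\pi_\fp$ of each $\fp\in\cP$ in $\oo_K[1/M]$, in such a way that all the ratios $\pi_\fp/\pi_{\fp'}$ are congruent to $1$ modulo $\fm$.
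Let $U$ be the group of units of $\oo_K$ congruent to $1$ modulo $\fm$, and let $H$ be the quotient of $(R/\delta)^*$ by the image of $U$.
We set
\[
h(\fp)=\pi_\fp\in H,\qquad s(\fp,\fp')=\leg{\pi_{\fp'}}{\fp}_m\ \text{ for }\fp\neq\fp',\qquad s(\fp,\fp)=1.
\]
The map $s$ is symmetric by Lemma~\ref{lem:recip}.(1).
By~\eqref{eq:size}, we have $\log\#H\leq k/1000$.

Let $\mathfrak d=\delta R\cap\oo_K$.
The group $H$ is the kernel of the map of ray class groups ${\rm Cl}_{\fm\mathfrak d}\to{\rm Cl}_\fm$.
A character $\chi$ of $H$ extends to ${\rm Cl}_{\fm\mathfrak d}$, and $\chi\circ h$ is a constant multiple of this extension on $\cP$.
If $\chi\neq1$, then the extension is ramified at a prime dividing $\mathfrak d$.
It follows that a test function agrees with a Hecke character, up to a constant factor of absolute value one and outside at most $2k$ primes.
This character is unramified at $\mathfrak q$, and its conductor satisfies $\log N\mathfrak f\ll k\log y$.
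If the test function is non-trivial, then the character is ramified at a prime dividing $\mathfrak d$ or at a prime of $\cP$.
By~\eqref{eq:bias}, we get
\begin{equation}\label{eq:test1}
|\EE_\cP\,\psi|\leq\varepsilon_m/2\quad\text{for every non-trivial test function }\psi.
\end{equation}

For $\fp\in\cP$, let $f_\fp\in\ff_p$ be the residue of $(\lambda^p-\lambda)/\pi_\fp$.
It is non-zero by (i).
By (iv), we can choose $\alpha_\fp\in\ff_p^*$ with $\alpha_\fp^2=-a_1$.
For $j\in\{0,1\}$, we set
\[
\tau_j(\fp)=\leg{\alpha_\fp^3f_\fp\,\delta^{-1}\eta^{-j}}{\fp}_m.
\]
We claim that, for at least one $j$, we have
\begin{equation}\label{eq:test2}
|\EE_\cP\,\psi\tau_j^{m/2}|\leq0.9\quad\text{for every test function }\psi.
\end{equation}
Otherwise, there are test functions $\psi_0,\psi_1$ such that each $\psi_j\tau_j^{m/2}$ has squared $L^2$-distance less than $0.2$ from a constant of absolute value one.
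The triangle inequality gives
\[
\Big|\EE_\cP\,\psi_0\bar\psi_1\leg{\eta}{\cdot}_2\Big|>0.6.
\]
This contradicts~\eqref{eq:bias}, since the corresponding Hecke character is ramified at $\mathfrak q$.
We fix $j$ satisfying~\eqref{eq:test2} and set $\tau=\tau_j$.

\medskip
\noindent\textit{Step 4:} We construct $w$.
\medskip

Draw $k^3$ elements of $\cP$ uniformly and independently, and divide them into groups $\cP_1,\dots,\cP_k$ of size $k^2$.
Each $t_\fp$ has a bounded number of prime factors, all at least $y^\kappa$.
So, for two given draws, the numbers $t_\fp$ have a common factor with probability $O(y^{-\kappa}\log^2y)$.
As $k^6\ll y^{2\kappa/3}$, with probability $1-o(1)$ these numbers are pairwise coprime.
In particular, the draws are then distinct.

There are $\exp(O(k\log y))$ functions of the form $\psi$ or $\psi\tau^{m/2}$ with $\psi$ a test function.
By Hoeffding's inequality, the averages of one of them over $\cP_i$ and over $\cP$ differ by more than $\varepsilon_m/2$ with probability at most $4\exp(-\varepsilon_m^2k^2/16)$.
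By~\eqref{eq:test1} and~\eqref{eq:test2}, the hypotheses of Proposition~\ref{prop:graph} hold with probability $1-o(1)$.

We apply that proposition with $h_0=w_0\eta^{-j}$, where $w_0$ is as in Lemma~\ref{lem:plane}.(3).
We obtain primes $\fp_1,\dots,\fp_k\in\cP$, with the $t_{\fp_i}$ pairwise coprime, and a unit $\epsilon\in U$ for which
\[
w:=\epsilon\,\eta^j\,\pi_{\fp_1}\cdots\pi_{\fp_k}\equiv w_0\pmod\delta.
\]
By Lemma~\ref{lem:recip}.(2), the unit $\epsilon$ is an $m$-th power modulo each $\fp_i$.
Hence, the equations involving $s$ and $\tau$ say that
\begin{equation}\label{eq:power}
\beta_\fp:=\frac{\delta\,(w/\pi_\fp)}{\alpha_\fp^3f_\fp}\in\ff_p^{*m}\qquad\text{for }\fp=\fp_1,\dots,\fp_k.
\end{equation}

\medskip
\noindent\textit{Step 5:} We construct the units.
\medskip

For $\fp=\fp_i$, the group $(R/\fp^2)^*$ is cyclic of order $p\mu t_\fp$.
Let $C_\fp$ be its subgroup of order $t_\fp$.
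It maps isomorphically onto $\ff_p^{*\mu}$.
The numbers $t_{\fp_i}$ are coprime to each other, to $\mu$, and to $\#(R/\delta)^*$.
They are smaller than $y$, so they are also coprime to the norms of $\fp_1,\dots,\fp_k$.
Thus, we have a decomposition into groups of pairwise coprime orders
\[
(R/\delta w^2)^*=C'\times C_{\fp_1}\times\dots\times C_{\fp_k}.
\]
Every subgroup is the product of its projections to these factors.
By (iii), the image of $R^*$ projects onto each $C_{\fp_i}$.
Therefore, it contains their product.

By (iv), the class of $\lambda^p$ modulo $\fp^2$ lies in $C_\fp$.
By~\eqref{eq:power}, we have $\beta_\fp^2\in\ff_p^{*\mu}$.
So there are units $u,u_1\in R^*$, both congruent to $1$ modulo $\delta$, with
\[
u\equiv\lambda^p\pmod{\fp^2}\qquad\text{and}\qquad u_1\equiv\beta_\fp^2\pmod\fp
\]
for $\fp=\fp_1,\dots,\fp_k$.
Set $u_2=uu_1$.
The element $a_1u_2-a_2u_1=a_1u_1(u-\lambda)$ is divisible by $w$.
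Modulo $\delta$, it is congruent to $a_1-a_2\equiv\gamma w^2$.
As $w$ and $\delta$ are coprime, there is $x\in R$ with
\[
a_1u_2-a_2u_1=w(\delta x+\gamma w).
\]
Dividing by $\pi_\fp$ and reducing modulo $\fp$, we get $a_1u_1f_\fp=(w/\pi_\fp)\,\delta x$ in $\ff_p$.
This means that $x=-u_1/(\alpha_\fp\beta_\fp)$, and so
\[
a_1x^2=-u_1^2/\beta_\fp^2=-u_1\quad\text{in }\ff_p.
\]
Since $w$ is squarefree in $R$, both conditions in~\eqref{eq:system} hold.
By Proposition~\ref{prop:criterion}, the $R$-integral points are dense in $\Pi_P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nodal}]
If the intersection is smooth, then we apply Theorem~\ref{thm:main}.
If it has a node, then the complement contains an open torus by~\cite[Theorem 1.2]{AdSFM24}.
We write one down.
The quadrics share a tangent plane at the node, so in suitable coordinates $q_i=zw+g_i(x,y,w)$.
The tangent cone of the intersection is given by $(g_2-g_1)(x,y,0)$, which is non-degenerate.
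After a linear change, we have $q_2-q_1=xy+cw^2$.
Then, the functions $x,q_1,q_2$ identify the open set $\{w=1,\ xq_1q_2\neq0\}$ with $\mathbb G_m^3$.
For $S$ large, the triples of $S$-units give a dense set of integral points.
\end{proof}

\section{Examples and questions}\label{sec:ex}

In this section, we give two examples and raise two questions.
The first example shows that Corollary~\ref{cor:nodal} fails for arbitrary pairs of smooth quadrics.

\begin{example}\label{ex:tangent}
Let $q_1=X_0^2+X_1^2+X_2^2+X_3^2$ and $q_2=q_1+X_0^2$.
These smooth quadrics are tangent along a conic.
At an $R$-integral point, the ratio $q_2/q_1=1+X_0^2/q_1$ is a unit.
Writing $q_1$ as a square times one of finitely many units, we see that this ratio has the form $1+ct^2$, with $t\in R$ and $c$ in a finite set.
By Siegel's theorem, it takes finitely many values.
Hence, for every $R$, the integral points lie on finitely many quadrics of the pencil.
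\end{example}

The second example explains why Fermat quotients appear in the proof.

\begin{example}\label{ex:wieferich}
In the setting of Lemma~\ref{lem:plane}, let $ze_1+xe_2+we_3$ be a vector with $x,z,w\in R$ at which $q_1$ and $q_2$ take unit values $u_1$ and $u_2$.
Let $\fp\nmid a_1a_2\delta$ be a prime of degree one with $\ord_\fp w=1$.
From $u_1\equiv-a_1x^2\pmod\fp$, we see that $x$ is a unit at $\fp$.
Then, the equation $a_1u_2-a_2u_1=w(\delta x+\gamma w)$ gives
\[
\ord_\fp\big(\lambda(P)u_1/u_2-1\big)=1.
\]
Thus, either $\lambda(P)$ or the unit $u_1/u_2$ is non-Wieferich at $\fp$.
\end{example}

The only reducible simple normal crossing quartic left is the union of a plane $\Pi$ and a cubic surface.
The planes tangent to the cubic at the points of $\Pi$ lead to equations $q(s)z=u-c(s)$, where $u$ is a unit and $q$ is a quadratic polynomial.
The modulus $q(s)$ plays the role of $w$, but its prime factors can no longer be chosen freely.

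\begin{question}
Are the integral points potentially dense in the complement of a plane and a smooth cubic surface that meet transversally?
\end{question}

The geometry in Section~\ref{sec:planes} is elementary, while Section~\ref{sec:proof} needs cancellation for characters whose conductors are exponentially large in a power of $y$.

\begin{question}
Can Theorem~\ref{thm:main} be proved without a zero-free half-plane?
\end{question}

\end{document}
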